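\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\fopt}{\mathrm{frac}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\li}{\mathrm{L}}
\newcommand{\he}{\mathrm{H}}

\title{Tight Competitive Ratios for Minimizing Weighted Flow Time\\ on a Single Machine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider jobs that arrive online and have to be scheduled preemptively on one machine so that their total weighted flow time is small. Let $W$, $P$, and $D$ be the ratios between the largest and the smallest weight, processing time, and density, and let $n$ be the number of jobs. The best known competitive ratio is $O(\log\min\{W,P,D\})$, due to Azar and Touitou [FOCS 2018]. In terms of $P$, this is exponentially larger than the deterministic lower bound of Bansal and Chan [SODA 2009] and doubly exponentially larger than the recent randomized lower bound of Lindermayr.

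We close both gaps. With $\lambda=\min\{\log W,\log\log P,\log\log D,\log\log n\}$, the optimal competitive ratio is $\Theta(\lambda)$ for deterministic algorithms and $\Theta(\log\lambda)$ for randomized algorithms. We give both algorithms and the matching deterministic lower bound. The algorithms need no advance knowledge of $W$, $P$, or $D$; for the guarantee in terms of $n$ they are given a bound on $n$. Our main tools are an online reduction to instances with $O(\lambda)$ distinct weights, and exchange properties of the covering constraints behind the offline PTAS of Armbruster, Rohwedder, and Wiese [STOC 2023].
\end{abstract}

\section{Introduction}

In the weighted flow time problem, one machine has to process a finite set of jobs $J$. A job $j$ has a release time $r_j\ge0$, a processing time or \emph{size} $p_j>0$, and a weight $w_j>0$. Preemption is allowed, and a schedule with completion times $C_j$ costs $\sum_j w_j(C_j-r_j)$. We study the online setting, in which $j$ is revealed, with its size and weight, only at time $r_j$. An algorithm is $\rho$-competitive if on each instance its expected cost is at most $\rho$ times the optimal cost $\OPT$; so randomized algorithms face an oblivious adversary. Throughout, $W,P,D\ge16$ are upper bounds on the ratio of any two weights, sizes, and densities $w_j/p_j$, respectively, and $n\ge16$ is an upper bound on $|J|$. Logarithms are binary.

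The approximability of the offline problem is now understood. After the constant factor approximations in~\cite{BGK,FKL,RW}, Armbruster, Rohwedder, and Wiese~\cite{ARW} found a PTAS. The online problem has remained wide open. Chekuri, Khanna, and Zhu~\cite{CKZ} gave an $O(\log^2P)$-competitive algorithm that needs to know $P$. Bansal and Dhamdhere~\cite{BD} achieved $O(\log W)$, and $O(\log n+\log P)$ in a semi-online setting. The best known ratio is $O(\log\min\{W,P,D\})$ by Azar and Touitou~\cite{AT}. On the other side, Bansal and Chan~\cite{BC} proved a lower bound of
\[
\Omega\Big(\min\Big\{\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\Big\}\Big)
\]
for deterministic algorithms. Very recently, Lindermayr~\cite{Lin} proved a lower bound of $\Omega(\min\{\log\log W,\allowbreak \log\log\log\min\{P,D,n\}\})$ for randomized algorithms.

These results rule out a constant ratio, but they leave open what the right ratio is and whether randomization improves it. We resolve both questions.

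\subsection{Our Contribution}

Let
\[
\lambda:=\min\{\log W,\ \log\log P,\ \log\log D,\ \log\log n\}.
\]
We show that the optimal competitive ratio is $\Theta(\lambda)$ for deterministic algorithms and $\Theta(\log\lambda)$ for randomized algorithms (Theorem~\ref{thm:main}). In terms of $P$, the upper bound drops from $O(\log P)$ to $O(\log\log P)$, and to $O(\log\log\log P)$ with randomization. In terms of $W$, the algorithm of~\cite{BD} turns out to be optimal among deterministic algorithms, while randomization gives $O(\log\log W)$. The randomized lower bound is the one of~\cite{Lin}. The other three bounds are proved here.

As in~\cite{Lin}, a schedule may share the machine among several jobs. Our algorithms use sharing, and knowledge of $n$, only for the guarantee in terms of $n$. They never need to know $W$, $P$, or $D$. As usual in competitive analysis we do not restrict the running time, and our randomized algorithm enumerates sets of jobs.

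Our starting point is the covering problem used in~\cite{ARW}, which has one constraint, or ray, for each interval $[s,t]$. It is observed there that all rays with the same $t$ can be summarized by one number, their maximum deficit, which is updated job by job. Online we do not know which jobs a good solution will select, so we track this number for all sets of jobs at once. We use it in three ways.

First, we reduce the problem online to instances with $O(\lambda)$ distinct weights, losing a constant factor (Section~\ref{sec:reduction}). Jobs that are much lighter than the current optimum can be treated as divisible, since rounding costs only one job for each combination of weight and size class. The difficulty is that the optimum changes over time. We therefore let each job be indivisible for small values of the optimum and divisible for large ones, and show that one schedule serves all values.

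Second, we give an $O(\log K)$-competitive randomized algorithm for $K$ distinct weights (Section~\ref{sec:random}). It repeatedly divides the machine between the heaviest jobs and all others, guided by random prices on the heavy jobs. Each of these up to $K$ steps may lose only a factor $1+1/K$. We obtain this precision from two exchange properties of the covering constraints.

Third, we give a recursive adversary that gains an additive constant in the ratio each time the weights double (Section~\ref{sec:lower}). Like the adversaries in~\cite{BC,Lin}, it plays subinstances on decreasing scales and then releases a heavy job. The new ingredient is an invariant for every prefix of the jobs that the algorithm is left with.

\subsection{Other related work}

For equal weights, the rule Shortest Remaining Processing Time (SRPT) is optimal~\cite{Sch}. For general weights, a machine of speed $1+\epsilon$ allows a ratio of $O(1/\epsilon)$~\cite{BLMP}. On two or more machines the lower bounds are polynomial~\cite{CKZ}. Covering formulations of the kind we use were developed by Bansal and Pruhs~\cite{BP}.

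The pair of bounds $\Theta(K)$ and $\Theta(\log K)$ also occurs in Meyerson's parking permit problem~\cite{Mey}, and this analogy guided our work. Our geometrically distributed prices are modeled on randomized ski rental~\cite{KMMO}. Combining an expensive subproblem with a cheap one at almost no loss is an idea from metrical task systems~\cite{BBBT}. Our treatment of $n$ is in the spirit of the offline reduction to polynomially bounded numbers by Feige, Kulkarni, and Li~\cite{FKL}.

\section{Covering Problem}\label{sec:cover}

We round all weights up to powers of two, which loses a factor of $2$. For a set of jobs $S$ we write $w(S)$ for its total weight, $S_t$ for its jobs released by time $t$, and $p(S,s,t)$ for the total size of its jobs released in $(s,t]$.

\paragraph*{Instances.}
We will divide the machine among subproblems. Hence we allow an instance to have a piecewise constant speed, which is revealed online. The \emph{capacity} of an interval is the integral of the speed over it. The \emph{backlog} $V(t)$ is the remaining work at time $t$ in a schedule that never idles unnecessarily.

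The notions below depend only on the order of the releases and the capacity between them. So we handle simultaneous releases one after the other and imagine a short pause of speed $0$ in front of each release. Then release times are positive and distinct, and for a release time $r$ we write $r^-$ for a moment in the preceding pause. Integrals over time always refer to the real time axis.

\paragraph*{Covers.}
A set $S\subseteq J_t$ is a \emph{cover at time $t$} if some schedule completes all of $J_t\setminus S$ by time $t$. Equivalently, for every $s\le t$,
\begin{equation}\label{eq:capacity}
\text{the jobs outside $S$ released in $[s,t]$ have total size at most the capacity of $[s,t]$.}
\end{equation}
These are the constraints of the rays in~\cite{ARW}. Let $\opt(t)$ be the minimum weight of a cover at time $t$. In any schedule the \emph{alive} (released and unfinished) jobs form a cover, and the cost is the integral of their weight. Thus $\int\opt(t)\,dt\le\OPT$. We call an algorithm \emph{locally $\rho$-competitive} if its expected alive weight is at most $\rho\cdot\opt(t)$ at all times $t$, for any speed function.

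For $S\subseteq J$, let $v_S(t)$ be the remaining work on $S$ in a schedule that never idles unnecessarily and gives $S$ the lowest priority. Then $S_t$ is a cover at time $t$ if and only if $v_S(t)=V(t)$. A release of $j$ increases $v_S$ by $p_j$ if $j\in S$ and leaves it unchanged otherwise. If there is no release in $(s,t]$, then $v_S(t)=\min\{v_S(s),V(t)\}$. Unrolling these rules gives, for all $s\le t$,
\begin{align}
v_S(t)&=\min\Big\{v_S(s)+p(S,s,t),\ \min_{s\le s'\le t}\big(V(s')+p(S,s',t)\big)\Big\}\label{eq:unroll}\\
&=\min_{0\le s'\le t}\big(V(s')+p(S,s',t)\big).\label{eq:min}
\end{align}
The minima are attained because of the pauses. The difference $V(t)-v_S(t)$ is the maximum deficit mentioned in the introduction.

\paragraph*{Profiles.}
The \emph{profile} at time $t$ is the non-decreasing function $o_t(y):=\max\{v_S(t):w(S)\le y\}$ for $y\ge0$. It is known online, and $o_t(y)=V(t)$ if and only if $y\ge\opt(t)$. The functions $A_t=o_t$ have the following properties for all $y$, the second one with equality.
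\begin{itemize}
\item[(A1)] If $j$ is released at time $r$, then $A_r(y)\ge A_{r^-}(y)$ and $A_r(y+w_j)\ge A_{r^-}(y)+p_j$.
\item[(A2)] If $r$ is the last release time up to $t$, then $A_t(y)\ge\min\{A_r(y),V(t)\}$.
\end{itemize}
The three lemmas of this section restate arguments from~\cite{BD,AT} in this language.

\begin{lemma}\label{lem:dominate}
If non-negative functions $A_t$ satisfy (A1) and (A2), then $A_t(\opt(t))\ge V(t)$ for all $t$.
\end{lemma}
\begin{proof}
By the update rules for $v_S$ and induction over the releases, $A_t(w(S_t))\ge v_S(t)$ for all $S$ and $t$. Apply this to a cover of minimum weight.
\end{proof}

\paragraph*{Bins.}
Suppose that each job is put into a \emph{bin} on arrival. A \emph{split} decides at each time which bin receives the machine, and it chooses a bin with positive backlog if there is one. Each bin $a$ then is an instance of its own, with quantities $V^a$, $v^a_S$, $o^a_t$, and $\opt^a$, and we have $V=\sum_aV^a$. Our splits never depend on how the jobs inside a bin are scheduled.

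Two of our splits work as follows. After a release at time $r$, we specify values $\alpha_a(y)\in[0,V^a(r)]$ that are non-decreasing in $y$. We choose a coordinatewise non-increasing path from $(V^a(r))_a$ to the origin that visits all vectors $(\alpha_a(y))_a$. In both cases finitely many axis-parallel segments suffice. Until the next release we move the vector of backlogs along this path, and we say that the split \emph{follows} $\alpha$. The vector of backlogs is then comparable with each $(\alpha_a(y))_a$, so
\begin{equation}\label{eq:follow}
\sum_a\min\{\alpha_a(y),V^a(t)\}=\min\Big\{\sum_a\alpha_a(y),\,V(t)\Big\}.
\end{equation}

\begin{lemma}\label{lem:balance}
For any assignment of jobs to bins there is a deterministic online split with $\opt^a(t)\le\opt(t)$ for all bins $a$ and times $t$.
\end{lemma}
\begin{proof}
Follow $\alpha_a=o^a_r$. The functions $A_t=\sum_ao^a_t$ satisfy (A1), and by~\eqref{eq:follow} also (A2). Since $o^a_t\le V^a(t)$, Lemma~\ref{lem:dominate} gives $o^a_t(\opt(t))=V^a(t)$ for every $a$.
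\end{proof}

\begin{lemma}[\cite{BD}]\label{lem:srpt}
If the jobs within each bin have equal weights, then a deterministic online algorithm keeps the alive weight of each bin at most $\opt(t)$. In particular, there is a locally $K$-competitive algorithm for instances with at most $K$ distinct weights.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:balance} and run SRPT in each bin. For a bin $a$ with weight $w$, let $A_t(y)$ be the sum of its $\lfloor y/w\rfloor$ largest remaining sizes. This satisfies (A1) and (A2) in the instance of the bin. By Lemma~\ref{lem:dominate}, at most $\opt^a(t)/w$ of its jobs are alive.
\end{proof}

\section{Reduction to Few Weights}\label{sec:reduction}

Let $Q\ge4$ be a power of two. For $a\in\mathbb Z$, \emph{group} $a$ consists of the jobs with weight in $[Q^a,Q^{a+1})$. It has at most $\log Q$ distinct weights. We use the groups as bins and set $b_a:=Q^{a+2}$. While Lemma~\ref{lem:balance} bounds the maximum of the values $\opt^a(t)$, we now want to bound their sum.

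\subsection{Splitting the machine among the groups}

For $x\in[0,1]^J$ define $v_x(t)$ by~\eqref{eq:min}, where job $j$ contributes $x_jp_j$. The \emph{fractional profile} is $f_t(y):=\max\{v_x(t):\sum_jw_jx_j\le y\}$. As the value of a parametric linear program, it is concave and piecewise linear. It is non-decreasing, it is at least $o_t$, and it satisfies (A1) and (A2), because $v_x$ obeys the same update rules as $v_S$. Let $\fopt(t)$ be the least $y$ with $f_t(y)=V(t)$.

\begin{lemma}\label{lem:groups}
There is a deterministic online split among the groups such that at each time $t$, with $y=\opt(t)$,
\[
\sum_{a:\,b_a>y}\opt^a(t)\;+\sum_{a:\,b_a\le y}\big(2\,\fopt^a(t)+b_a\big)\;\le\;10y .
\]
\end{lemma}
\begin{proof}
Call a vector $\varphi\ge0$ \emph{feasible for $y$} if $\varphi_a=0$ whenever $b_a>y$, and $\sum_{a'\ge a}\varphi_{a'}\le y-b_a$ whenever $b_a\le y$. Define
\[
A_t(y):=\sum_{a:\,b_a>y}o^a_t(y)\;+\max_{\varphi\text{ feasible for }y}\ \sum_{a:\,b_a\le y}f^a_t(b_a+\varphi_a).
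\]
Groups without released jobs do not affect this value and can be ignored.

We first check (A1). The inequality $A_r\ge A_{r^-}$ is clear. Let the new job $j$ belong to group $a$, let $\varphi$ attain $A_{r^-}(y)$, and let $y'=y+w_j$. If $b_a\le y$, we increase $\varphi_a$ by $w_j$. If $y<b_a\le y'$, we set $\varphi_a=y'-b_a$. Otherwise we keep $\varphi$. The result is feasible for $y'$. In each case the argument in the term of group $a$ grows by $w_j$, so this term grows by at least $p_j$. No other term decreases. Here we used $f\ge o$ for groups that move from the first sum to the second.

Next we show that, at a fixed time, the maximizers can be chosen non-decreasing in $y$. Let $y$ grow from $0$. Among the groups with $b_a\le y$, always increase at unit rate the coordinate $\varphi_a$ for which $f^a(b_a+\varphi_a)$ has the largest right derivative, breaking ties by index. The resulting vector $\varphi(y)$ is feasible for $y$. For $\xi>0$, let $\ell_a(\xi)$ be the length of the initial interval on which $f^a(b_a+\cdot)$ has slope greater than $\xi$. Up to a term independent of $\varphi$, the objective equals
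\[
\int_0^\infty\sum_a\min\{\varphi_a,\ell_a(\xi)\}\,d\xi .
\]
Fix $\xi$, and let $y_0\le y$ be minimal such that the process uses slopes greater than $\xi$ throughout $[y_0,y)$. Each group with $b_a<y_0$ has $\varphi_a(y_0)\ge\ell_a(\xi)$, so it contributes as much as possible to the integrand. The groups with $b_a\ge y_0$ contribute $y-y_0$ in total, and no feasible vector gives them more. Hence $\varphi(y)$ is a maximizer.

After a release at time $r$, the split follows $\alpha_a(y):=o^a_r(y)$ for $y<b_a$ and $\alpha_a(y):=f^a_r(b_a+\varphi_a(y))$ for $y\ge b_a$. These values are non-decreasing in $y$ and sum to $A_r(y)$. Until the next release, the vector $\varphi(y)$ shows that $A_t(y)\ge\sum_a\min\{\alpha_a(y),V^a(t)\}$. So~\eqref{eq:follow} yields (A2).

Now let $y=\opt(t)$. By Lemma~\ref{lem:dominate}, the term of each group $a$ in $A_t(y)$ equals $V^a(t)$. If $b_a>y$, this means $\opt^a(t)\le y$, and hence $\opt^a(t)=0$ if $Q^a>y$. At most two groups satisfy $Q^a\le y<b_a$, so the first sum in the lemma is at most $2y$. If $b_a\le y$, then $\fopt^a(t)\le b_a+\varphi_a$ for the maximizer $\varphi$. Over these groups we have $\sum b_a\le2y$ and $\sum\varphi_a\le y$, so the second sum is at most $8y$.
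\end{proof}

\subsection{Bounded ratios}

The \emph{size class} of job $j$ is $\lfloor\log p_j\rfloor$. The following rounding argument is standard.

\begin{lemma}\label{lem:round}
Let $J'\subseteq J_t$ be a set of jobs of group $a$ in which each weight occurs with at most $Q$ size classes, and let $x\in[0,1]^{J'}$. There is a set $S\subseteq J'$ with $w(S)\le2\sum_jw_jx_j+b_a$ and $p(S,s,t)\ge\sum_{j\in J':\,r_j>s}x_jp_j$ for all $s$.
\end{lemma}
\begin{proof}
Select all jobs with $x_j\ge1/2$. For each pair of a weight and a size class, scan the remaining jobs by decreasing release time. Select a job whenever it increases $\lceil2\sum x_j\rceil$, where the sum is over the scanned jobs. At each point of the scan we have selected exactly $\lceil2\sum x_j\rceil$ jobs, and sizes in a class differ by a factor less than $2$. This gives the bound on $p(S,s,t)$. Rounding up costs at most one job per pair. The distinct weights in the group sum to less than $Q^{a+1}$, so these jobs weigh at most $b_a$.
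\end{proof}

In the next lemma and in Lemma~\ref{lem:n}, $\rho$ is one of the functions $\rho(K)=K$ and $\rho(K)=\log K$. We assume that for each $K\ge2$ we have a locally $O(\rho(K))$-competitive algorithm $\mathcal A_K$ for instances with at most $K$ distinct weights. The reductions themselves are deterministic.

\begin{lemma}\label{lem:ratios}
Let $\lambda'=\min\{\log W,\log\log P,\log\log D\}$. There is a locally $O(\rho(\lambda'))$-competitive algorithm that does not know $W$, $P$, or $D$.
\end{lemma}
\begin{proof}
We say that $K$ \emph{suffices} for a set of jobs if (a) it has at most $K$ distinct weights, or (b) each weight occurs with at most $2^K$ size classes. If we know that (a) holds, we run $\mathcal A_K$. If we know that (b) holds, we apply Lemma~\ref{lem:groups} with $Q=2^K$ and run $\mathcal A_K$ in each group. Lemma~\ref{lem:round} and~\eqref{eq:min} give $\opt^a(t)\le2\,\fopt^a(t)+b_a$, and therefore $\sum_a\opt^a(t)\le10\,\opt(t)$. In both cases we are locally $O(\rho(K))$-competitive.

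After rounding there are at most $\log W+2$ weights, each with at most $\log\min\{P,D\}+3$ size classes. So some $K=O(\lambda')$ suffices for $J$. For $i\ge1$ define $K_i$ by $\rho(K_i)=2^i$. When a job arrives, take the least $i$ such that $K_i$ suffices for all jobs seen so far. Put the job into bin $(i,\mathrm a)$ if (a) holds and into bin $(i,\mathrm b)$ otherwise. Each bin satisfies its condition. We split the machine by Lemma~\ref{lem:balance} and run the corresponding algorithm in each bin. The ratio is $O(\sum_i2^i)$, summed over the indices in use, which is $O(\rho(\lambda'))$.
\end{proof}

\subsection{Bounded number of jobs}

Now suppose that $n$ is known and the machine has speed $1$. In this subsection we work on the real time axis. Let $N=4n$ and $\epsilon=1/N^2$. We first show that we can afford to set aside an $\epsilon$-fraction of the machine.

\begin{lemma}\label{lem:slow}
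Let $\opt^-(t)$ be the minimum weight of a cover at time $t$ when the speed is $1-\epsilon$. Then $\int\opt^-(t)\,dt\le7\,\OPT$.
\end{lemma}
\begin{proof}
Fix an optimal schedule for speed $1$ and a time $t$. For each $\ell\in\{N^k:k\in\mathbb Z\}$, call a job $j$ \emph{prominent} if $p_j\le N\ell$ and $j$ receives at least $\ell/N$ units of processing in $[t-\ell,t]$. If the prominent jobs together receive at least $\ell/2$ units there, we mark a lightest one. Let $S$ consist of the jobs alive at time $t$ and the jobs marked for any $\ell$.

We verify~\eqref{eq:capacity} for speed $1-\epsilon$. The case $s=t$ is trivial. For $s<t$ choose $\ell$ with $\ell\le t-s<N\ell$. The jobs outside $S$ released in $[s,t]$ are processed entirely within $[s,t]$, so each has size less than $N\ell$. If a job was marked for $\ell$, then it takes $\ell/N$ units of $[t-\ell,t]$ away from them. Otherwise they receive at most $\ell/2+n\ell/N=3\ell/4$ units there. In both cases their total size is at most $t-s-\ell/N\le(1-\epsilon)(t-s)$.

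Let $q_j(t)$ be the processing that $j$ receives in $[t-\ell,t]$. The job marked for $\ell$ has weight at most $\frac2\ell\sum_jw_jq_j(t)$, where the sum is over the jobs with $\ell/N\le p_j\le N\ell$. We have $\int q_j(t)\,dt=\ell p_j$, and each job occurs for at most three values of $\ell$. So the marked jobs contribute at most $6\sum_jw_jp_j\le6\,\OPT$ to the integral.
\end{proof}

\begin{lemma}\label{lem:n}
Given $n$, there is an $O(\rho(\log\log n))$-competitive algorithm.
\end{lemma}
\begin{proof}
Let $Q$ be the least power of two with $Q\ge5\log n+6$. We run the split of Lemma~\ref{lem:groups} with speed $1-\epsilon$. In addition, each group receives speed $\epsilon/n$ from its first release on; the split ignores this extra speed. We run $\mathcal A_{\log Q}$ in each of these faster instances. Let $\opt^{a+}(t)$ be the minimum weight of a cover in the faster instance of group $a$. Clearly $\opt^{a+}(t)\le\opt^a(t)$.

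Fix $t$ and let $\sigma>0$ be the time since the last release. Call a released job \emph{long} if $p_j>n\sigma$ and \emph{short} if $p_j\le\epsilon\sigma/n^2$. The other jobs lie in at most $\log(n^3/\epsilon)+2\le Q$ size classes. Take a vector attaining $\fopt^a(t)$, round it on these other jobs by Lemma~\ref{lem:round}, and add all long and short jobs of the group. This is a cover without the extra speed. The short jobs have total size at most $\epsilon\sigma/n$, and each interval $[s,t]$ that contains a release of the group gains at least this much capacity. So by~\eqref{eq:capacity} we may drop them in the faster instance. Lemma~\ref{lem:groups} now gives
\[
\sum_a\opt^{a+}(t)\le10\,\opt^-(t)+w(\{j:j\text{ is long at time }t\}).
\]
A job $j$ is long only within $p_j/n$ time after one of the releases, hence for at most $p_j$ time in total. By Lemma~\ref{lem:slow}, the right-hand side integrates to at most $71\,\OPT$. Finally, $\log Q=O(\log\log n)$.
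\end{proof}

Combining Lemma~\ref{lem:srpt} with Lemmas~\ref{lem:ratios} and~\ref{lem:n} gives our deterministic upper bound.

\begin{theorem}\label{thm:det}
There is a deterministic $O(\min\{\log W,\log\log P,\log\log D\})$-competitive algorithm that needs no advance knowledge. Given $n$, there is a deterministic $O(\log\log n)$-competitive algorithm.
\end{theorem}

\section{Randomized Algorithm}\label{sec:random}

We now construct a locally $O(\log K)$-competitive algorithm for $K$ distinct weights. Suppose that we can already schedule the light jobs with ratio $\rho$ and want to add heavy jobs. Lemma~\ref{lem:balance} would increase the ratio by one for each new weight. However, a unit of weight in the optimum of the light bin costs us $\rho$, while a unit of heavy weight costs us only about one. So keeping a heavy job alive pays for itself once this lowers the light optimum by a $1/\rho$-fraction of the job's weight. We give each heavy job a price and keep it alive, roughly, if it saves more light weight than its price. We lose only when price and saving nearly tie. For random prices, the gains from lower prices make up for this loss.

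Throughout this section each job is classified on arrival as \emph{light} or \emph{heavy}, and all light jobs have weight at most $\gamma$. We write $S^\li$ and $S^\he$ for the light and the heavy jobs of a set $S$.

\subsection{Splitting the machine between light and heavy jobs}

Assume that each heavy job has a \emph{price} $\pi_j\ge0$ and an \emph{auxiliary weight} $u_j$, which is a positive integral multiple of $\gamma$. Define
\[
z(S):=w(S^\li)+\sum_{j\in S^\he}\pi_j,\qquad u(S):=\sum_{j\in S^\he}u_j,\qquad h(S):=z(S)+u(S).
\]
We use a light bin with the weights $w_j$ and a heavy bin with the weights $u_j$. In particular, $o^\he_t$ and $\opt^\he$ refer to the auxiliary weights. The \emph{slack} of a set $X$ at time $t$ is
\[
o^\li_t(h(X_t))+o^\he_t(u(X_t))-v_X(t).
\]
By (A1), a release never decreases the slack. A set $X\subseteq J_t$ is \emph{intact} at time $t$ if its slack was non-negative at all times up to $t$. It is \emph{critical} if it is intact, its slack is zero, $o^\he_t(u(X))=V^\he(t)$, and $v_X(t)<V(t)$. Our split serves the light bin if a critical set exists, and the heavy bin otherwise.

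Let us check that this is well defined. A critical set $X$ has $o^\li_t(h(X))<V^\li(t)$, so the light bin has positive backlog. While we serve the light bin, $X$ stays critical until $V$ drops to $v_X$. After that it cannot be critical again before the next release. If $V>0$ and no set is critical, then $V^\he>0$, since otherwise $\emptyset$ would be critical. While we serve the heavy bin, the slack of an intact set $X$ decreases only if $o^\he_t(u(X))=V^\he(t)$ and $v_X(t)<V(t)$. So $X$ becomes critical before its slack can turn negative. Hence there are finitely many switches, and a set can cease to be intact only while we serve the light bin.

The next lemma says that a critical set can be completed to a cheap cover.

\begin{lemma}\label{lem:complete}
If $X$ is critical at time $t$, then there is a cover $X'$ at time $t$ with the same heavy jobs as $X$ and with $h(X')<\opt^\li(t)+\gamma$.
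\end{lemma}
\begin{proof}
Let $\beta=o^\li_t(h(X))$ and $\Delta=V^\li(t)-\beta$. Since $X$ is critical, $v_X(t)=\beta+V^\he(t)=V(t)-\Delta$ and $\Delta>0$. Let $Z$ be a cover of the light bin at time $t$ with weight $\opt^\li(t)$, and let $\delta(s)=p(Z,s,t)-p(X^\li,s,t)$. Let $r\ge0$ be minimal such that $\delta(s)<\Delta$ for all $s\in[r,t]$. By~\eqref{eq:min} for $Z$,
\begin{equation}\label{eq:late}
V^\li(s)+p(X^\li,s,t)>V^\li(s)+p(Z,s,t)-\Delta\ge\beta\qquad\text{for all }s\in[r,t].
\end{equation}
If $r=0$, this gives $v^\li_{X^\li}(t)>\beta$, which contradicts $w(X^\li)\le h(X)$. So $r$ is the release time of a job $j\in Z\setminus X$, and $\delta(r^-)\ge\Delta$. We exchange the light jobs after $r$ and give $j$ to both sets:
\begin{align*}
X'&:=X^\he\cup\{i\in X^\li:r_i<r\}\cup\{i\in Z:r_i\ge r\},\\
Z'&:=\{i\in Z:r_i\le r\}\cup\{i\in X^\li:r_i>r\}.
\end{align*}
For $s<r$ we have $V^\li(s)+p(Z',s,t)=V^\li(s)+p(Z,s,t)-\delta(r)>\beta$. Together with~\eqref{eq:late} this shows $v^\li_{Z'}(t)>\beta$, and hence $w(Z')>h(X)$. Since $h(X')+w(Z')=h(X)+w(Z)+w_j$, we obtain $h(X')<\opt^\li(t)+\gamma$.

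It remains to show that $V(s)+p(X',s,t)\ge V(t)$ for all $s\le t$. For $s<r$,
\[
V(s)+p(X',s,t)=V(s)+p(X,s,t)+\delta(r^-)\ge v_X(t)+\Delta=V(t).
\]
Now let $s\ge r$. Take a set of light jobs released by time $s$ that attains $o^\li_s(h(X_s))$, and add the jobs of $X^\li$ released after $s$. The resulting set $Y$ has weight at most $h(X)$, so $v^\li_Y(t)\le\beta$. In formula~\eqref{eq:unroll} for $v^\li_Y(t)$, the second entry exceeds $\beta$ by~\eqref{eq:late}. Thus the first entry satisfies $o^\li_s(h(X_s))+p(X^\li,s,t)\le\beta$. As the slack of $X$ was non-negative at time $s$,
\begin{align*}
\beta+V^\he(t)=v_X(t)&\le v_X(s)+p(X,s,t)\\
&\le o^\li_s(h(X_s))+V^\he(s)+p(X,s,t)\le\beta+V^\he(s)+p(X^\he,s,t).
\end{align*}
We cancel $\beta$ and add the inequality $V^\li(t)\le V^\li(s)+p(Z,s,t)$. This gives $V(t)\le V(s)+p(X',s,t)$.
\end{proof}

\begin{lemma}\label{lem:twobins}
Let $T$ be any time and let $S$ be a cover at time $T$ that minimizes $z$. Then $\opt^\li(T)\le z(S)+u(S)$ and $\opt^\he(T)\le u(S)$.
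\end{lemma}
\begin{proof}
It suffices to show that $S$ is intact at time $T$, since then $v_S(T)=V(T)$ forces $o^\li_T(h(S))=V^\li(T)$ and $o^\he_T(u(S))=V^\he(T)$.

Otherwise let $t<T$ be the infimum of the times at which the slack of $S$ is negative. At time $t$ the slack is zero and decreasing, we serve the light bin, and some set $X$ is critical. For the slack to decrease, we must have $o^\li_t(h(S_t))=V^\li(t)$ and $v_S(t)<V(t)$. The equation means $h(S_t)\ge\opt^\li(t)$. Moreover,
\[
o^\he_t(u(S_t))=v_S(t)-V^\li(t)<V^\he(t)=o^\he_t(u(X)).
\]
Hence $u(X)>u(S_t)$, and so $u(X)\ge u(S_t)+\gamma$. The cover $X'$ from Lemma~\ref{lem:complete} therefore satisfies
\[
z(X')=h(X')-u(X)<h(S_t)+\gamma-u(S_t)-\gamma=z(S_t).
\]
Also $v_{X'}(t)=V(t)\ge v_S(t)$. By~\eqref{eq:unroll}, the set $X'\cup(S\setminus S_t)$ is a cover at time $T$. This contradicts the choice of $S$.
\end{proof}

\subsection{Exchanging heavy jobs}

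Fix a time $t$. For a set $H\subseteq J_t$ of heavy jobs, let $\Phi(H)$ be the minimum weight of a set of light jobs that completes $H$ to a cover of the whole instance at time $t$, or $\infty$ if there is none. Adding jobs to $H$ does not increase $\Phi(H)$. We show that, up to a small error, two sets of heavy jobs save no more together than they do separately.

\begin{lemma}\label{lem:exchange}
If $H_0,H_1,H_2$ are pairwise disjoint and $\Phi(H_0)<\infty$, then
\[
\Phi(H_0\cup H_1)+\Phi(H_0\cup H_2)\le\Phi(H_0)+\Phi(H_0\cup H_1\cup H_2)+6\gamma\,|H_1\cup H_2|.
\]
\end{lemma}
\begin{proof}
Let $S^+$ and $S^-$ be covers attaining $\Phi(H_0)$ and $\Phi(H_0\cup H_1\cup H_2)$. We go through their symmetric difference by decreasing release time and define a continuous walk on the real line, starting at $0$. It moves up by $p_j$ for $j\in S^+$ and down by $p_j$ for $j\in S^-$. After the jobs released in $(s,t]$, its position is $p(S^+,s,t)-p(S^-,s,t)$. We append a dummy step that returns to $0$. All steps of heavy jobs move down.

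We claim that the walk can be colored red and blue, where a step may use both colors, such that
\begin{itemize}
\item the steps of $H_1$ are red and the steps of $H_2$ are blue,
\item at every point, the net displacement in each color lies between $0$ and the position of the walk, and
\item at most $6|H_1\cup H_2|$ steps use both colors.
\end{itemize}
Cut the walk at its zeros into excursions. This cuts each step into at most two pieces. Excursions without heavy pieces are colored blue. Consider an excursion with $m\ge1$ heavy pieces. We traverse it forwards if it is negative and backwards if it is positive, so that all heavy pieces move away from $0$. We keep a red and a blue counter, both non-negative, whose sum is the distance from $0$. A heavy piece gets its prescribed color and increases the counter of this color. All other movement gets the \emph{active} color, initially blue, and changes its counter. We switch the active color only when its counter is about to become negative.

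At the start and after each switch, the inactive counter is zero. So there is no further switch before the next heavy piece, and there are at most $m$ switches. Both counters vanish at both ends of the excursion. Hence, in either direction of traversal, they equal the net displacements of the two colors, up to the sign of the excursion. A step with two colors contains a switch or an endpoint of an excursion with heavy pieces. There are at most $m+2\le3m$ such points per excursion and at most $2|H_1\cup H_2|$ heavy pieces in total. This proves the claim.

Let $S_1$ consist of $S^+\cap S^-$, the up-steps that are not entirely red, and the down-steps that are not entirely blue. If $R$ is the red displacement after the jobs released in $(s,t]$, then
\[
p(S_1,s,t)\ge p(S^+,s,t)-R\ge\min\{p(S^+,s,t),\,p(S^-,s,t)\}.
\]
By~\eqref{eq:min}, $S_1$ is a cover, and its heavy jobs are $H_0\cup H_1$. Swapping the colors gives a cover $S_2$ with heavy jobs $H_0\cup H_2$. A job of the symmetric difference lies in both $S_1$ and $S_2$ only if its step uses both colors. The lemma follows.
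\end{proof}

\subsection{Choosing the prices}

Lemma~\ref{lem:twobins} needs a gap between the light and the heavy weights. So we add $G$ weights at a time, and scheduling them by Lemma~\ref{lem:srpt} costs a factor $G$. To keep this factor out of the final ratio, we favor one random weight. It gets a low price and is scheduled at constant cost. By Lemma~\ref{lem:exchange}, the cost of each other weight is paid by the outcomes in which that weight is favored.

\begin{lemma}\label{lem:step}
Let $G\ge15$ be an integer and $\rho_0=176G^2$. Suppose that the heavy weights lie in $\{\omega2^k:0\le k<G\}$ and the light weights are at most $2^{-G}\omega$. There is a randomized online split, together with an online schedule for the heavy bin whose alive weight is $\mathrm{alg}^\he(t)$, such that for all $t$
\[
\E\big[\opt^\li(t)+\mathrm{alg}^\he(t)/\rho_0\big]\le\big(1+2^{-G^2}\big)\,\opt(t).
\]
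\end{lemma}
\begin{proof}
Let $\eta=1/(88G^2)=2/\rho_0$, and note that $\eta\ge2^{-G}$. \emph{Class} $k$ consists of the jobs of weight $\omega2^k$. At the start we draw a class $i$ uniformly at random. Independently, we draw $d\in\{0,\dots,G^2\}$, where $\Pr[d=x]=2^{-x-1}$ for $x<G^2$ and $\Pr[d=G^2]=2^{-G^2}$. For a heavy job $j$ we set
\[
(\pi_j,u_j):=\begin{cases}\big((\frac14-\frac d{8G^2})\,w_j,\ \eta w_j\big)&\text{if $j$ is in class $i$,}\\[2pt] \big(\frac12w_j,\ \eta Gw_j\big)&\text{otherwise.}\end{cases}
\]
We use the split of Lemma~\ref{lem:twobins} with $\gamma=\eta\omega$. In the heavy bin we apply Lemma~\ref{lem:srpt} to the classes and the auxiliary weights. The alive jobs of each class then have auxiliary weight at most $\opt^\he(t)$. Hence $\mathrm{alg}^\he(t)\le(\frac1\eta+\frac{G-1}{\eta G})\,\opt^\he(t)\le\rho_0\,\opt^\he(t)$.

Fix $t$. Let $F(i,d)$ be the minimum of $z$ over the covers at time $t$, and let $H$ be the set of heavy jobs of a minimizer. Define the \emph{gain} $\Gamma(i,d):=\opt(t)-F(i,d)$ and let $\bar\Gamma$ be its expectation. By Lemma~\ref{lem:twobins},
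\begin{equation}\label{eq:goal}
\opt^\li(t)+\mathrm{alg}^\he(t)/\rho_0\le\opt(t)-\Gamma(i,d)+2u(H).
\end{equation}
Let $H^*$ be the set of heavy jobs of a cover of weight $\opt(t)$, so that $\opt(t)=\Phi(H^*)+w(H^*)$. All prices are at most $w_j/2$, so $\Gamma(i,d)\ge w(H^*)/2\ge0$ for all $i$ and $d$. The gain is non-decreasing in $d$. We write $H^{(k)}$ for the jobs of $H$ in class $k$.

We start with the favored class. For $d<G^2$, evaluating the minimizer at the prices for $d+1$ shows that $w(H^{(i)})\le8G^2\,\Gamma(i,d+1)$. For $d=G^2$, the price is $w_j/8$, so $w(H^{(i)})\le8F(i,d)\le8\,\opt(t)$. Since $\Pr[d=x]\le2\Pr[d=x+1]$ for $x<G^2$,
\begin{equation}\label{eq:favored}
\E\big[w(H^{(i)})\big]\le16G^2\bar\Gamma+8\cdot2^{-G^2}\opt(t).
\end{equation}

Now fix $(i,d)$ and a class $k\ne i$. Let $H_1=H^{(k)}\setminus H^*$ and $H_2=H\setminus(H^{(k)}\cup H^*)$. The choice of $H$ gives $\Phi(H)+\pi(H)\le\Phi(H^*\cup H_2)+\pi(H^*)+\pi(H_2)$. As $H_1\cup H_2\subseteq H\subseteq H^*\cup H_1\cup H_2$, this implies
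\[
\Phi(H^*\cup H_2)-\Phi(H^*\cup H_1\cup H_2)\ge\pi(H_1)-\pi(H^*)\ge\tfrac12w(H_1)-\tfrac12w(H^*).
\]
We apply Lemma~\ref{lem:exchange} with $H_0=H^*$ and the bound $2^{-G}\omega$ on the light weights. Using $|H|\le w(H)/\omega$, we get
\[
\Phi(H^*\cup H_1)\le\Phi(H^*)+\tfrac12w(H^*)-\tfrac12w(H_1)+6\cdot2^{-G}w(H).
\]
Therefore
\[
F(k,0)\le\Phi(H^*\cup H_1)+\tfrac12w(H^*)+\tfrac14w(H_1)\le\opt(t)-\tfrac14w(H_1)+6\cdot2^{-G}w(H),
\]
and hence $w(H^{(k)})\le w(H_1)+w(H^*)\le6\,\Gamma(k,0)+24\cdot2^{-G}w(H)$. We sum over $k\ne i$ and use $\sum_k\Gamma(k,0)\le G\bar\Gamma$:
\[
u(H)/\eta=w(H^{(i)})+G\sum_{k\ne i}w(H^{(k)})\le w(H^{(i)})+6G^2\bar\Gamma+24G^22^{-G}w(H).
\]
The last term is at most $w(H)/2\le u(H)/(2\eta)$. So $2u(H)\le4\eta\,w(H^{(i)})+24\eta G^2\bar\Gamma$, and~\eqref{eq:favored} yields
\[
\E[2u(H)]\le88\eta G^2\bar\Gamma+32\eta\,2^{-G^2}\opt(t)\le\bar\Gamma+2^{-G^2}\opt(t).
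\]
Taking expectations in~\eqref{eq:goal} completes the proof.
\end{proof}

\begin{lemma}\label{lem:logK}
For each $K\ge2$ there is a randomized locally $O(\log K)$-competitive algorithm for instances with at most $K$ distinct weights.
\end{lemma}
\begin{proof}
Let $G=\max\{15,\lceil\sqrt{\log K}\,\rceil\}$, so that $2^{-G^2}\le1/K$ and $\rho_0=O(\log K)$. The \emph{band} of job $j$ is $\lfloor(\log w_j)/G\rfloor$. We separate odd and even bands by Lemma~\ref{lem:balance}, losing a factor of $2$. Suppose that $m\le K$ bands of one parity are non-empty. We apply Lemma~\ref{lem:step} with the highest of them as the heavy jobs, and we schedule the light bin recursively with fresh randomness. The instance of the light bin does not depend on this fresh randomness. By induction, the expected alive weight is at most
\[
\E\big[\rho_0(1+\tfrac1K)^{m-1}\opt^\li(t)+\mathrm{alg}^\he(t)\big]\le\rho_0(1+\tfrac1K)^m\,\opt(t)\le e\rho_0\,\opt(t).
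\]
We need not know the non-empty bands in advance. Until a band receives its first job, its split simply passes the machine on to the lighter jobs.
\end{proof}

Combining Lemma~\ref{lem:logK} with Lemmas~\ref{lem:ratios} and~\ref{lem:n} gives our randomized upper bound.

\begin{theorem}\label{thm:rand}
There is a randomized $O(\min\{\log\log W,\log\log\log P,\log\log\log D\})$-competitive algorithm that needs no advance knowledge. Given $n$, there is a randomized $O(\log\log\log n)$-competitive algorithm.
\end{theorem}

\section{Lower Bound}\label{sec:lower}

Fix a deterministic online algorithm and an integer $k\ge1$. The machine has speed $1$. Let $N=(4^{k+1}-1)/3$ and $M=4\cdot3^N$. For $1\le a\le N$ define $s_a=M^{N+2-a}$ and $U_a=s_1+\dots+s_a$, and let $U_0=0$. Then
\begin{equation}\label{eq:scales}
U_m-U_a\le\tfrac12\,3^{-N}s_a\qquad\text{for }1\le a\le m\le N.
\end{equation}
The adversary makes $N$ \emph{moves}. Each consists of releasing one job and possibly waiting. It maintains a list $j_1,\dots,j_m$ of distinct jobs, initially empty, which the algorithm will not have finished. Position $a$ of the list has a \emph{label} $x_a\ge1$, and we set $x_0=0$. The strategy is the procedure $\mathcal G_k$, defined as follows.

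\paragraph*{Procedure $\mathcal G_0$.}
If the list has length $m$, release a job of weight $1$ and size $s_{m+1}$. Append it to the list with label $x_m+1$.

\paragraph*{Procedure $\mathcal G_i$ for $i\ge1$.}
Let $l$ be the current length of the list. Run $\mathcal G_{i-1}$ four times. Let $m>l$ be the new length and $t$ the current time. Release a job $j$ of weight $2^i$ and size $p_j=U_m-U_l$. For $l<a\le m$, let $t_a=t+p_j+U_m-U_a$. Suppose that this is move number $\tau$. Call $a$ \emph{good} if, without further releases, the algorithm has at least $3^{-\tau}s_a$ units of $j$ left at time $t_a$. The adversary can determine this because the algorithm is deterministic.
\begin{itemize}
\item If there is a good index, let $a$ be the smallest one. Wait until $t_a$, delete all positions after $a$, and replace $j_a$ by $j$.
\item Otherwise let $a=m$, wait until $t_m$, and keep the list.
\end{itemize}
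In both cases, replace $x_b$ by $\min\{x_b,x_l+2^i\}$ for all $b$ with $l<b\le a$.

\medskip
A run of any procedure leaves the earlier positions and their labels unchanged and adds at least one position.

\begin{lemma}\label{lem:list}
Suppose that move $\tau$ ends at time $t$ with a list of length $m$. Then $V(t)=U_m$. For each position $b$ we have $o_t(x_b)\ge U_b$, and the algorithm has at least $3^{-\tau}s_b$ units of $j_b$ left.
\end{lemma}
\begin{proof}
We use induction on $\tau$. For a move of $\mathcal G_0$ the claims follow from (A1). Consider the last move of $\mathcal G_i$, in the notation of its definition. We have $V(t_a)=U_a$. After the release of $j$, (A1) gives $o_t(x_l+2^i)\ge U_l+p_j=U_m$. With (A2) this proves the claim on the labels.

If $j$ enters the list, it has enough work left because $a$ is good. For any other job $j_b$ that stays in the list, it suffices to show that it receives at most $2\cdot3^{-\tau}s_b$ units in $[t,t_a]$. If $b\le l$, this holds since $t_a-t\le2(U_m-U_l)\le3^{-N}s_b$ by~\eqref{eq:scales}. If $b>l$, then $b$ is not good, so $j$ would receive more than $p_j-3^{-\tau}s_b$ units in $[t,t_b]$. This leaves less than $U_m-U_b+3^{-\tau}s_b\le2\cdot3^{-\tau}s_b$ units for other jobs, and $t_a\le t_b$.
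\end{proof}

Consider a run of $\mathcal G_i$ that extends the list from length $l$ to length $m$. At its end, define for $l<a\le m$
\[
X(a):=x_a-x_l\qquad\text{and}\qquad Y(a):=w(\{j_{l+1},\dots,j_a\}).
\]

\begin{lemma}\label{lem:prefix}
We have $6Y(a)-iX(a)\ge-2^i$ for all $a$ with $l<a\le m$, and $6Y(m)-iX(m)\ge2^{i+1}$.
\end{lemma}
\begin{proof}
For $i=0$ we have $X(m)=Y(m)=1$. Let $i\ge1$ and $w=2^{i-1}$. In each of the four runs of $\mathcal G_{i-1}$, all values of $X$ are at most $w$. By induction, $6Y-iX$ is therefore at least $-2w$ on each prefix of such a run, and at least $w$ on the whole run. Both $X$ and $Y$ add up over consecutive runs. So before the last move, $6Y-iX$ is at least $-2w=-2^i$ at every position, and at least $4w=2^{i+1}$ at the last position.

Lowering labels only increases these values, so we are done if no index is good. Otherwise a job of weight at most $w$ at the new last position is replaced by a job of weight $2w$. The value there becomes at least $-2w+6w=2^{i+1}$.
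\end{proof}

\begin{theorem}\label{thm:lower}
For all $W,P,D,n\ge16$, every deterministic online algorithm has competitive ratio $\Omega(\lambda)$ on the instances that obey these bounds.
\end{theorem}
\begin{proof}
Run $\mathcal G_k$. Suppose that it ends at time $T$ with a list of total weight $Y$ and last label $x\ge1$. By Lemmas~\ref{lem:list} and~\ref{lem:prefix}, $\opt(T)\le x$ and $Y\ge kx/6$. Each job in the list has at least $3^{-N}s_N\ge N2^k\ge Y$ units left.

We finish with the usual stream of small jobs~\cite{BLMP,BC}. Let $\bar w$ and $\bar p$ be the total weight and size of the $N$ old jobs, and let $Z=\bar w(T+\bar p)$. At each of the times $T,T+1,\dots,T+Z-1$ we release a job of size $1$ and weight $1$. Consider a time in $[T,T+Z)$. If the algorithm has spent less than $Y$ units on old jobs since $T$, then the whole list is alive. Otherwise at least $Y$ jobs of the stream are alive. So the algorithm pays at least $ZY$.

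An offline schedule can leave weight at most $x$ alive at time $T$, process each job of the stream on arrival, and then finish the old jobs. This costs at most $Z(x+1)+\bar w(T+\bar p)\le3Zx$. Hence the competitive ratio is at least $k/18$.

All weights lie in $[1,2^k]$, all sizes lie in $[1,2s_1]$, and $T\le\bar p$. Thus the size ratio, the density ratio, and the number of jobs are at most $2^{O(N^2)}=2^{O(16^k)}$. We can therefore take $k=\Omega(\lambda)$, unless $\lambda$ is below an absolute constant, in which case the theorem is trivial.
\end{proof}

Lindermayr~\cite[Theorem~1.2]{Lin} proved that for all $W,P,D,n\ge16$, every randomized online algorithm has competitive ratio $\Omega(\min\{\log\log W,\log\log\log\min\{P,D,n\}\})=\Omega(\log\lambda)$ on the instances that obey these bounds. With Theorems~\ref{thm:det}, \ref{thm:rand}, and~\ref{thm:lower}, we arrive at our main result.

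\begin{theorem}\label{thm:main}
Let $W,P,D,n\ge16$ and $\lambda=\min\{\log W,\log\log P,\log\log D,\log\log n\}$. Consider preemptive weighted flow time on a single machine with at most $n$ jobs and with weight, size, and density ratios at most $W$, $P$, and $D$. The optimal competitive ratio is $\Theta(\lambda)$ for deterministic algorithms and $\Theta(\log\lambda)$ for randomized algorithms.
\end{theorem}

\end{document}
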